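\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb C}
\newcommand{\Wr}{\mathrm{Wr}}

\begin{document}

\title{Abelian varieties of bounded degree of irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which complex abelian varieties of a given dimension admit a generically finite rational map of bounded degree onto a uniruled variety. Up to an isogeny of bounded degree, they are those with a factor that is a surface or carries a polarization of bounded degree. It follows that simple abelian varieties of dimension at least three and bounded degree of irrationality form a bounded family. We also characterize the abelian threefolds of bounded degree of irrationality, and show that this degree is unbounded on the isogeny class of a product of three pairwise non-isogenous elliptic curves.
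\end{abstract}

\maketitle

\section{Introduction}

The \emph{degree of irrationality} $\irr(X)$ of an $n$-dimensional variety $X$ is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^n$. For abelian surfaces it is now known exactly. Lee proved that $\irr(E\times F)=3$ for all elliptic curves $E$ and $F$ \cite{Lee}. Building on work of Martin \cite{Mar}, Huang, Jiang and Yang showed that it is $3$ for surfaces with a polarization of type $(1,1)$, $(1,2)$, $(1,3)$ or $(1,6)$, and $4$ for all others \cite{HJY}. The uniform bound $4$, due to Chen \cite{Chen} and Chen--Stapleton \cite[Corollary D]{CS}, holds although abelian surfaces do not form a bounded family.

Huang, Jiang and Yang ask for a version of their classification in dimension three. More generally, one would like to know what a bound on $\irr(A)$ says about an abelian variety $A$. We say that $A$ has a \emph{$C$-small factor} if there is an isogeny $A\to A_1\times A_2$ of degree at most $C$, where $A_1\ne0$ is either a surface or has a polarization of degree at most $C$. We allow $A_2=0$.

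\begin{Thm}\label{main}
For all $n,d\geq1$ there is a constant $C=C(n,d)$ such that every $n$-dimensional abelian variety with a dominant rational map of degree at most $d$ onto a uniruled $n$-fold has a $C$-small factor. Conversely, an abelian variety with a $C$-small factor admits such a map, of degree bounded in terms of $n$ and $C$.
\end{Thm}

There is no genericity assumption, and no condition on the Picard number or the endomorphisms.

\begin{Cor}\label{cor}
\begin{enumerate}[(1)]
\item On a set of simple abelian varieties of dimension $n\ge3$, the degree of irrationality is bounded if and only if the least degree of a polarization is bounded.
\item On a set of abelian threefolds, the degree of irrationality is bounded if and only if, for some $C$, every member has a polarization of degree at most $C$ or an isogeny of degree at most $C$ onto the product of an elliptic curve and an abelian surface.
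\end{enumerate}
\end{Cor}

Earlier lower bounds in higher dimension depend only on $n$. Alzati and Pirola proved that $\irr(A)\ge n+1$ \cite{AP}. Colombo, Martin, Naranjo and Pirola proved that $\irr(A)\ge(3n+1)/2$ for very general $A$ with $n\ge3$, and asked whether $\irr(A)$ depends on the polarization \cite{CMNP}. See \cite{CM} for a survey. Our constant $C(n,d)$ is not effective. For $n\ge4$ we do not decide whether a bound on $\irr(A)$ forces $A$ to be a product of small factors, up to an isogeny of bounded degree.

Here is the plan. After removing a finite group quotient, we have a map $X=A/\Gamma\dashrightarrow W$ that does not factor. The canonical class of its Galois closure gives a polarization $H$ on $W$, and the main point is to bound the Seshadri constant of $H$. If it were large, we could construct a function whose poles are controlled by $K_X$ and which distinguishes the sheets that meet along a ramification divisor from the other sheets. A Schwarz lemma and the Hodge index theorem then show that $K_X$ controls all of the ramification, which is impossible because $K_X$ is exceptional. So $A$ has a fibration with bounded fibers. We enlarge this fibration until it exhibits a small factor.

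The auxiliary function and the Wronskian are modelled on Roth's method. The Hodge index theorem was applied to fiber products of surface covers by Kulikov \cite{Kul}, and to triple covers by abelian surfaces in \cite{HJY}. Our use of ages follows Koll\'ar and Larsen \cite{KL}.

Section~2 gives an example. Section~3 treats fibrations, Section~4 bounds the Seshadri constant, and Section~5 proves Theorem~\ref{main}. All varieties are complex. We write $D\preceq D'$ if $D'-D$ is pseudo-effective, and $\varepsilon(H)$ for the Seshadri constant of $H$ at a very general point.

\section{Example}

Let $E_1,\dots,E_n$ be pairwise non-isogenous elliptic curves. For a prime $p$, choose points $t_i\in E_i$ of order $p$ and put
\[
A_p=(E_1\times\dots\times E_n)/\langle(t_1,\dots,t_n)\rangle .
\]
For $n=2$ we have $\irr(A_p)\le4$. Theorem~\ref{main} shows that the picture changes with a third curve.

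\begin{Prop}
If $n\ge3$, then $\irr(A_p)\to\infty$ as $p\to\infty$.
\end{Prop}

\begin{proof}
Fix $C$, and let $A_p\to A_1\times A_2$ exhibit a $C$-small factor. It suffices to bound $p$.

The abelian subvarieties of $A_p$ are the images of the subproducts. Two nonzero complementary ones meet in $p$ points. If $A_2\neq0$, the kernel of the isogeny contains such an intersection, so $p\le C$.

If $A_2=0$, then $A_1$ is not a surface, so $A_p$ has a polarization $L$ of bounded degree. Its pullback to the product is a product polarization, of degrees $a_1,\dots,a_n$, whose kernel contains $(t_1,\dots,t_n)$. Thus $p\mid a_i$ for all $i$, and $h^0(L)=a_1\cdots a_n/p\ge p^{n-1}$.
\end{proof}

If the curves $E_i$ are defined over $\overline{\mathbb Q}$, so are all the $A_p$.

\section{Fibrations with bounded fibers}

A \emph{fibration} is a dominant rational map whose general fiber is irreducible of positive dimension. The base may be a point. The first statement is a variant of a result of Hwang and Keum \cite{HK}.

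\begin{Prop}\label{sesh}
Let $H$ be nef and big on a smooth projective $n$-fold $W$, with $\varepsilon(H)<c$. Then $W$ has a fibration whose general fiber $F$, of dimension $r$, satisfies $H^r\cdot F\le(nc)^r$.
\end{Prop}

\begin{proof}
There is an irreducible family of pointed irreducible curves $(C_t,x_t)$ such that the $x_t$ are dense in $W$ and $H\cdot C_t<c\operatorname{mult}_{x_t}C_t$. Given an irreducible $Z\subset W\times W$ dominating both factors, we prolong it by replacing a general pair $(x,x_t)\in Z$ with the pairs $(x,y)$, $y\in C_t$. Every component of the result contains $Z$. Starting from the diagonal and passing to a larger component at most $n$ times, we reach a $Z$ equal to its prolongation.

Let $(x,y)\in Z$ be general, and let $F$ be the component of the fiber $Z_x$ through $y$. The curves issuing from general points of $F$ lie in $F$. Hence $Z_y\subset F$, and $Z_y=F$ by dimension. So the general fibers of $Z$ are irreducible and $Z_x=Z_y$. They are therefore the fibers of a fibration.

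We now work on a general fiber $F$. For general $x\in F$, let $\mathcal K_s(x)\subset H^0(F,mH)$ consist of the sections of multiplicity at least $s$ at $x$. Suppose that a general element of $\mathcal K_s(x_t)$ has multiplicity $l$ along $C_t$. Differentiating in $t$, as in \cite[Proposition 2.3]{EKL}, gives a section that is nonzero on $C_t$ and has multiplicity at least $s-l$ at $x_t$. Thus $l>s-cm$, and $\mathcal K_s(x_t)\subset\mathcal K_{s-cm}(y)$ for $y\in C_t$. A general point of $F$ is reached in at most $n$ such steps, so $\mathcal K_s(x)=0$ for $s>ncm$. Counting jets as $m\to\infty$ gives the bound.
\end{proof}

\begin{Prop}\label{fib}
Let $q\colon A\dashrightarrow T$ be a fibration of an abelian $n$-fold. Suppose that a rational map from $A$ to a projective space sends the general fiber $F$ birationally onto a variety of degree at most $v$. Then $A$ has a $C$-small factor, with $C=C(n,v)$.
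\end{Prop}

\begin{proof}
We use descending induction on $r=\dim F$. The varieties $F$ have smooth models that, together with their hyperplane classes, lie in a bounded family. Let $S\subset A$ be the group of translations preserving $F$.

Suppose first that the identity component $B$ of $S$ is nonzero. By Ueno's theorem, $F\to F/B$ is the Iitaka fibration. By Noetherian induction on the bounded family, its fibers have bounded degree, and the pushforward of the hyperplane class to their Albanese variety has bounded degree. So the line bundle $L$ defining the given map restricts to a polarization of bounded degree on $B$. The composite $A\xrightarrow{\phi_L}\widehat A\to\widehat B$ then gives an isogeny $A\to\widehat B\times A/B$ of bounded degree, and $\widehat B$ is a small factor.

Otherwise $F$ is of general type, $r<n$, and $S$ is finite of bounded order. Choose general linear coordinates $z_1,\dots,z_n$ on $A$. Let $\xi_1,\dots,\xi_r$ be the rational vector fields tangent to the fibers with $\xi_az_b=\delta_{ab}$ for $a,b\le r$. Their poles are bounded by a nonzero effective divisor $D$, whose class is $c_1$ of the normal sheaf of the fibration. The differential of $q$ gives
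\[
D\preceq-q^*K_T
\]
for any smooth projective model $T$ of the base.

The Gauss map of $F$ is generically finite, of degree at most $\operatorname{vol}(K_F)$. Hence the subfields of $\C(F)$ generated by the functions $\xi^\alpha z_b$ with $1\le|\alpha|\le j$ stabilize at a bounded $j$. The limit is $\C(F/S)$, since two general points at which all these derivatives agree differ by an element of $S$. These functions define a rational map $\Theta$ on $A/S$ that is birational on $F/S$. The image $\Theta(F)$ is determined by $n$ holomorphic $1$-forms on a member of a bounded family, so it has bounded degree. It is therefore cut out by forms of a bounded degree $e$.

Let $M_1,\dots,M_s$ be the monomials of degree $e$ in the coordinates of $\Theta$. Their linear relations on $F$ form the kernel of the matrix $(\xi^\alpha M_i)_{|\alpha|<s}$. This kernel defines a map from $T$ to a Grassmannian, which we may assume to be a morphism. Let $N_T$ be the pullback of the Pl\"ucker class. The minors of the matrix have poles bounded by $cD$ for a bounded $c$, so
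\[
q^*N_T\preceq cD\preceq-c\,q^*K_T .
\]
Testing on a general complete intersection curve in $A$ shows that $K_T+\frac1{2c}N_T$ is not pseudo-effective.

By \cite{BCHM}, a minimal model program for this divisor ends with a Mori fiber space $T'\to T_0$. Since $N_T$ is base point free, $T'$ is terminal. The general fiber $T_1$ is thus a terminal Fano variety, and is bounded by \cite{Bir}. The divisor $-2cK_{T'}-N_{T'}$ is ample on $T_1$, so the map from $T_1$ to the Grassmannian is bounded too. Consequently $\Theta$ and a bounded relative anticanonical system send the general fiber of $A/S\dashrightarrow T_0$ birationally onto a variety of bounded degree. This fiber has dimension greater than $r$, and the induction hypothesis applies.
\end{proof}

\section{A bound for the Seshadri constant}

In this section we assume the following.
\begin{itemize}
\item A finite group $\Gamma$ acts on the abelian $n$-fold $A$, freely in codimension one, and $X=A/\Gamma$ is terminal.
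\item $X\dashrightarrow W$ has degree $m\ge2$, and $\C(X)/\C(W)$ has no proper intermediate field.
\item The Galois closure $Y$ of $A$ over $W$, with group $G$, is not birational to an abelian variety.
\end{itemize}
Let $G_A\subset G$ be the subgroup fixing $\C(A)$.

\begin{Prop}\label{pol}
On a smooth model of $Y$ there are base-point-free $G$-invariant divisors $\Lambda$ and $H$ with the following properties.
\begin{enumerate}[(1)]
\item A multiple of $\Lambda$ is pulled back from a quotient of $A$ of dimension less than $n$.
\item $H$ comes from a model of $W$, and $H\preceq|G|(m_0K_Y+\Lambda)$ with $m_0=m_0(n)$.
\item For each subgroup $J\subset G$, the $J$-invariant functions with poles bounded by $H$ define a birational map of $Y/J$.
\end{enumerate}
\end{Prop}

\begin{proof}
By \cite[Theorem 13]{Kaw}, $\kappa(Y)>0$, and the general Iitaka fibers of $Y$ are generically finite over translates of an abelian subvariety $B\subset\operatorname{Alb}(Y)$. This subvariety is stable under the linear action of $G$. The map $B\to A$ is finite and $G_A$-invariant, so $G_A$ acts trivially on $B$.

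Let $P$ be the quotient of $\operatorname{Alb}(Y)$ by a $G$-stable complement of $B$. Then $\dim P<n$, and $G_A$ acts on $P$ by translations. Let $\Lambda$ be the pullback of a very ample $G$-invariant divisor on $P$. It satisfies (1). It is big on the Iitaka fibers, so $K_Y+\Lambda$ is big, and the general fibers of $Y\to P$ are of general type. By \cite{HM}, their $m_0$-canonical maps are birational for some $m_0(n)$. Hence $|m_0K_Y+\Lambda|$ is birational if $\Lambda$ is chosen sufficiently positive. Let $H$ be $|G|$ times its mobile part. Norms of sections give the Chow forms of the orbits, and (2) and (3) follow.
\end{proof}

\begin{Prop}\label{core}
The Seshadri constant $\varepsilon(H)$ on $W$ is bounded in terms of $n$ and $|G|$.
\end{Prop}

The proof occupies the rest of this section.

\subsection{Notation}
Suppose that there is a sequence of such situations with $\varepsilon(H)\to\infty$. We may assume that $G$ and its subgroups are the same in all of them. Fix a nonprincipal ultrafilter on the indices. We suppress the index, take limits along the ultrafilter, and require each assertion only for a set of indices in the ultrafilter. A \emph{constant} is independent of the index, and $C$ denotes various constants. Choose a rational $\delta$ with $2<\delta\,\varepsilon(H)<3$, so that $\delta\to0$.

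Take $W$ smooth and projective, with $H$ base point free and with the branch locus of $Y$ having simple normal crossings. From now on $Y$, $A'$ and $X'$ are the normalizations of $W$ in $\C(Y)$, $\C(A)$ and $\C(X)$. They have quotient singularities, so they are $\mathbb Q$-factorial and klt, and $A'\to A$ is a morphism. We pull divisors back to $Y$ without comment. The conjugate maps $x_1,\dots,x_m\colon Y\to X'$ are the \emph{sheets}, and $x_1$ factors through $A'$. The group $G$ permutes the sheets primitively.

Let $R_j$ be the pullback by $x_j$ of the ramification divisor of $X'\to W$. Its components are the prime divisors whose inertia group moves the sheet $j$. Let $E$ and $R_A$ be the divisors, on $A'$ and on $Y$, of a holomorphic volume form of $A$. Put
\[
M=K_Y+\Lambda,\qquad K_0=K_W+\Lambda+n\delta H,\qquad K_j=K_0+R_j .
\]
The integer $k$ will be sufficiently large and divisible, depending on the index. Put
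\[
\mathcal S=H^0(X',\delta kH),\qquad d_k=\binom{n+k}{n},
\]
and let $\mathcal A$ be the direct image of $\mathcal O_{X'}$ on $W$.

\begin{Lem}\label{wr}
The divisor $K_W+n\delta H$ is pseudo-effective. There is an effective $\mathbb Q$-divisor $\Wr\preceq K_0$ on $W$, depending on $k$, with the following property. At a general point $w$ of any prime divisor $B\subset W$, the map
\[
\mathcal S\longrightarrow\mathcal A(\delta kH)\otimes\mathcal O_W/\mathfrak m_w^{k+1}
\]
has corank at most $Cd_k\ord_B\Wr$.
\end{Lem}

\begin{proof}
Since $\delta\,\varepsilon(H)>2$, the space $\mathcal S$ generically generates the bundle of $2k$-jets of $\mathcal A(\delta kH)$, which has rank $md_{2k}$. Let $\Wr$ be the divisor of a nonzero maximal minor, divided by $kmd_{2k}$. Then
\[
\Wr\equiv\delta H+\tfrac2{n+1}K_W+\tfrac1{mk}c_1(\mathcal A).
\]
As $-2c_1(\mathcal A)$ is the discriminant, $K_W+n\delta H$ is pseudo-effective and $\Wr\preceq K_0$.

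Take coordinates $(t,y)$ at $w$ with $B=\{t=0\}$, and restrict to the arc $y=0$. There the jet of $s$ is $s(t+\tau,y)$ modulo $(\tau,y)^{2k+1}$. Substitute $\tau=\tau'-t$ and reduce modulo $(\tau',y)^{k+1}+(t^{k+1})$. This is a well-defined surjection, and it sends the jet of $s$ to $s(\tau',y)$, which does not involve $t$. Hence the order of the minor is at least $k+1$ times the corank.
\end{proof}

Since $X$ is terminal of index at most $|\Gamma|$, we have $E\preceq CK_{X'}$. Each ramification divisor of $Y\to W$ is ramified on some conjugate of $A'$, so $K_Y\preceq K_W+C\sum_{\sigma\in G}\sigma(E-K_W)$. With Lemma~\ref{wr} and Proposition~\ref{pol} this gives
\begin{equation}\label{basic}
E,\ \delta H,\ R_1\preceq CK_1,\qquad H,\ R_A,\ K_j\preceq CM,\qquad M\preceq C\sum_{j=1}^mK_j .
\end{equation}

A \emph{b-divisor} is a $\mathbb Q$-Cartier divisor on a birational model of $Y$, viewed as a function on the divisorial valuations $\mu$ of $\C(Y)$. Its \emph{trace} is its pushforward to $Y$. We write $|s|=e^{-\mu(s)}$, so that $\log|s|=-\operatorname{div}s$. The maximum of two b-divisors is a b-divisor, and it is nef if both are. By the negativity lemma, a nef b-divisor is at most the pullback of its trace. We shall use Siu's inequality \cite[Theorem 2.2.15]{Laz}:
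\[
x\preceq n\,\frac{x\cdot y^{n-1}}{y^n}\,y\qquad\text{for $x$ nef and $y$ nef and big.}
\]

By \cite{BCHM}, the big divisor $M$ has a minimal model. Let $N\le M$ be the resulting nef b-divisor, so that $M\cdot N^{n-1}=N^n$. Let $Z\subset Y$ be the preimage of a general complete intersection curve in a general fiber of the quotient in Proposition~\ref{pol}(1). It avoids all divisors exceptional over $A$. The components of $M-N$ are uniruled, hence exceptional over $A$. Therefore
\begin{equation}\label{test}
N\cdot Z=M\cdot Z>0,\qquad K_1\cdot Z=n\delta H\cdot Z=o(M\cdot Z).
\end{equation}

\subsection{The Hodge index theorem}
Call a nef b-divisor $v$ \emph{bounded} if $v\preceq CM$. By Siu's inequality this is equivalent to $v\preceq CN$. Call it \emph{controlled} if for every constant $\epsilon>0$ there is a constant $C$ with $v\preceq CK_1+\epsilon M$. Let $\mathcal B$ and $\mathcal U$ be the spaces of differences of effective nef b-divisors that are bounded and controlled, respectively. Both are closed under maxima, and $\mathcal U\subset\mathcal B$. For differences of bounded nef b-divisors, the limit
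\[
\langle v_1\cdots v_n\rangle=\lim\,(v_1\cdots v_n)/N^n
\]
is finite.

Let $\nu$ be the largest integer such that $\langle v^\nu N^{n-\nu}\rangle>0$ for some controlled $v$, and fix such a $v$. We have $\nu<n$, since otherwise Siu's inequality gives $N\preceq Cv$, contrary to \eqref{test}. Define
\[
\deg x=\langle x\,v^\nu N^{n-\nu-1}\rangle .
\]
This is nonnegative on effective b-divisors. It vanishes on controlled ones, and hence on $\mathcal U$, by the maximality of $\nu$.

\begin{Lem}\label{hodge}
\begin{enumerate}[(1)]
\item Let $w\preceq C_0M$ be nef, with $\deg w\le\epsilon$ for a constant $0<\epsilon\le1$. Then $w\preceq C(v+\epsilon N)$, where $C$ depends only on $C_0$ and $v$.
\item Let $b\in\mathcal U$ and $r\in\mathcal B$ be effective, with $\min(b,r)=0$. If $\langle b\,w^{n-1}\rangle>0$ for some bounded nef $w$, then $\deg r=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Expanding gives $\langle w(v+\epsilon N)^{n-1}\rangle\le C\epsilon^{n-\nu}$ and $\langle(v+\epsilon N)^n\rangle\ge\epsilon^{n-\nu}\langle v^\nu N^{n-\nu}\rangle$. Apply Siu's inequality.

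(2) Write $b=q'-q$ with $q,q'$ controlled. Replacing $v$ by $v+q+q'$ and $N$ by $N+w$ does not change $\nu$ and can only increase $\deg r$. After this replacement $\langle bN^{n-1}\rangle>0$, and $\nu\geq1$.

For $0\le a\le\nu-1$ put $(x,y)_a=\langle xy\,v^aN^{n-2-a}\rangle$. By the Hodge index theorem this form has at most one positive direction. Since $b$ is effective and $q'$ and $v-q$ are nef,
\[
(b,b)_a\ge-(b,q)_a\ge-(b,v)_a .
\]
We claim that $(b,N)_a>0$ for all these $a$. This holds for $a=0$. Suppose that it holds for some $a\le\nu-2$, so that $(v,v)_a>0$. If $(b,v)_a=0$, then $(b,b)_a\ge0$, so $b$ lies in the radical of the form, a contradiction. Hence $(b,N)_{a+1}=(b,v)_a>0$.

For $a=\nu-1$ the products $(v,v)_a$, $(b,v)_a$ and $(b,b)_a$ vanish, by the maximality of $\nu$. The products $(b,N)_a$, $(v,N)_a$ and $(N,N)_a$ are positive. So $b$ is a positive multiple of $v$ modulo the radical. On a common model $b$ and $r$ have disjoint supports, so $(r,b)_a=0$. Therefore $\deg r=(r,v)_a=0$.
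\end{proof}

\subsection{Taylor series}
Let $P=\max_{f\in V}\log|f|$ for a finite-dimensional space $0\neq V\subset\C(A)$. We call $P$ a \emph{linear system on $A$}. Let $L$ be its pushforward to $A$, and let $s\in\C(Y)^*$ satisfy $\log|s|\le P$.

Given a valuation $\mu$, choose a local equation $\vartheta$ of $L$ at the center of $\mu$. The invariant vector fields of $A$ give the Taylor series of $\vartheta s$ in $\C(Y)[[\zeta_1,\dots,\zeta_n]]$. Divide it by a scalar of absolute value $\max_{f\in V}|\vartheta f|$, and call the result $\tilde s$. Let $n_j(s)$ be the logarithm of the largest absolute value of a coefficient of $\tilde s$ of degree at most $j$. It does not depend on the choices. Put
\[
z(s)=-n_0(s)=P-\log|s| .
\]
Symmetric polynomials of degree $i$ in such functions are always measured against $iP$.

Extend scalars to a complete field with value group $\mathbb R_{>0}$. Let $\mathcal T_\rho$ be the algebra of series converging on $|\zeta_i|\le e^{-\rho}$, with its Gauss norm $\|\cdot\|_\rho$. This algebra is normal, the norm is multiplicative, and $\log\|F\|_\rho$ is a convex function of $\rho$.

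\begin{Lem}\label{jets}
\begin{enumerate}[(1)]
\item $z(s)$ and $z(s)+n_j(s)$ are effective nef b-divisors.
\item The trace of $n_j(s)$ is at most $2jR_A$. If $s\in\C(A)$, it is at most $2jE$.
\item For $s_1,\dots,s_r\in\C(A)^*$ and an integer $\kappa\ge1$, put
\[
p=\max\Bigl(0,\ \max_{i,j}\frac{n_j(s_i)}{j+\kappa}\Bigr).
\]
Then $\|\tilde s_i\|_p\le e^{\kappa p}$, the trace of $p$ is at most $2E$, and $p+\frac1\kappa\sum z(s_i)$ is an effective nef b-divisor.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) We have $z(s)\equiv P$. On a suitable model, the $j$-jet of $s$ spans a line subbundle of the jet bundle $J^j(L)$. Dually, $z(s)+n_j(s)$ is the class of a line bundle quotient of $J^j(L)^\vee\otimes L$. This bundle is an iterated extension of trivial bundles, so it is nef.

(2) Along a prime divisor $D\subset Y$, an invariant vector field has a pole of order at most $\ord_DR_A$. It therefore lowers orders by at most $1+\ord_DR_A$, and it preserves the local ring if $\ord_DR_A=0$. If $D$ is exceptional over $A$, then $1+\ord_DR_A\le2\ord_DE$. If it is not, and $s\in\C(A)$, all derivatives of $\vartheta s$ are regular.

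(3) For $s\in\C(A)$ and large $j$ we have $n_j(s)=L-P\ge0$. So the maximum involves finitely many $j$, and the assertions follow from (1) and (2).
\end{proof}

\subsection{An auxiliary function}
For a set $I$ of at least two sheets, let $R_I$ be the sum of the prime divisors of $Y$ whose inertia group has $I$ as an orbit. An element $g\in\C(A)\otimes_{\C(W)}\C(X)$ has one image $g_j\in\C(Y)$ for each sheet, and $G_A$ permutes these images.

\begin{Lem}\label{aux}
Let $1\in I$ with $2\le|I|<m$, and let $a,\lambda\geq1$ be constants. There are a constant $\theta>0$ and, for large divisible $k$, an element $g$ with the following properties.
\begin{enumerate}[(1)]
\item $g_1=0$, and $g_j\ne0$ for $j\ne1$.
\item $P=\max_j\log|g_j|$ is a linear system on $A$, and $P\preceq CkK_1$.
\item Put $u_j=(P-\log|g_j|)/k$. If $D$ is a component of $R_I$ with $\ord_DR_A\le a$ and $\ord_D\Wr\le\theta$, then
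\[
\ord_Du_j\ge\tfrac12\quad(j\in I),\qquad \ord_Du_j\le\tfrac1{4\lambda}\quad(j\notin I).
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Choose a constant $\eta>0$, small in terms of $a$, $\lambda$ and $|G|$, and then $\theta$ small in terms of $\eta$. Choose an integer $q$ with $(1+1/q)^n<1+\theta$.

\emph{Construction.} Put $V_0=H^0(A',qk(E+\delta H))$. For a subspace $V\subset V_0$, let $\rk V$ be the rank of the map $f\otimes s\mapsto f\cdot j^k(s)$ on $V\otimes\mathcal S$, where $j^k$ is the $k$-jet on the smooth locus of $A'$. Its kernel consists of the functions $\Phi$ on $A'\times X'$ that vanish to order greater than $k$ along the graph of $A'\to X'$. Since $\Omega^1_{A'}\subset\mathcal O(E)^{\oplus n}$ and $E+\delta H$ is big,
\[
\rk V_0\le d_k\,h^0\bigl(A',(q+1)k(E+\delta H)\bigr)<(1+\theta)d_k\dim V_0 .
\]
Choose $V\subset V_0$ minimizing $\rk V-(1+\theta)d_k\dim V$. Then $V\ne0$. Let $\mathcal M\subset V\otimes\mathcal S$ be the kernel.

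\emph{Zero estimate.} Let $D$ be as in (3), and let $y\in D$ be general. Choose $f_0\in V$ of least order along $D$, and let $V_+\subset V$ consist of the elements of greater order. The image of $\mathcal M$ in $(V/V_+)\otimes\mathcal S$ has codimension
\[
\rk V-\rk V_+\le(1+\theta)d_k\dim(V/V_+).
\]
Evaluation at $\dim(V/V_+)$ general points of $D$ is an isomorphism on $V/V_+$. It follows that
\[
\mathcal L=\{(\Phi/f_0)(y,\cdot)\mid\Phi\in\mathcal M\}
\]
has codimension at most $(1+\theta)d_k$ in $\mathcal S$. It lies in the space $\mathcal S_1$ of sections vanishing to order greater than $k$ at $x_1(y)$.

Let $j\notin I$, so that $x_j(y)\ne x_1(y)$. By Lemma~\ref{wr}, $\mathcal S_1$ has codimension at least $(1-C\theta)d_k$ in $\mathcal S$, and its image in the $k$-jets at $x_j(y)$ has codimension at most $C\theta d_k$. The image of $\mathcal L$ therefore has codimension at most $C\theta d_k$. So some element of $\mathcal L$ has multiplicity at most $\eta k$ at $x_j(y)$.

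A general $\Phi\in\mathcal M$ has this property for all such $D$ and $j$. We also impose it, for all $j\ne1$, along one further prime divisor outside the ramification locus and outside $\Wr$. The same argument applies there.

\emph{Differentiation.} Put $k_0=\lceil|G|\eta k\rceil$. Let $L_V$ be the divisor on $A$ associated with $V$, and let $\Theta$ be a general very ample divisor on $A$. The bundle $J^{k_0}(L_V)^\vee\otimes L_V(2\Theta)$ is an iterated extension of copies of $\mathcal O_A(2\Theta)$, so it is globally generated. A general section is a differential operator $\mathcal D\colon V\to H^0(A,L_V+2\Theta)$. Let $g$ be the image of $(\mathcal D\otimes1)\Phi$. Then $g_1=0$, since $k_0\le k$.

Fix $D$ and $y$ as above. Consider $(\Phi/f_0)(y',x_j(y''))$ as a regular function on $Y\times Y$ near $(y,y)$, using a local generator of $\delta kH$ on $W$. Its multiplicity is greater than $k$ if $j\in I$, and at most $k_0$ if $j\notin I$. Differentiate at most $k_0$ times in the local coordinates of $y'$, and restrict to the diagonal. For $j\in I$ every such derivative has order at least $k-k_0$ along $D$. For $j\notin I$ one of them has order at most $k_0$.

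Passing to invariant vector fields, and from $f_0$ to a local generator of $L_V$, shifts these orders by a number independent of $j$, with an error of at most $(a+1)k_0$. As $\mathcal D$ is general, we get
\[
\ord_Du_j\ge1-(a+4)k_0/k\quad(j\in I),\qquad\ord_Du_j\le(a+3)k_0/k\quad(j\notin I).
\]
The further divisor shows that $g_j\neq0$ for $j\ne1$.

By Lemma~\ref{jets}(2), the trace of $P$ is at most $2k_0E+qk(E+\delta H)+2\Theta+\delta kH$. For large $k$ we have $\Theta\preceq\delta kH$, so $P\preceq CkK_1$ by \eqref{basic}. Finally, $P=\max_i\frac1i\log|\Psi_i|$, where $\Psi_i\in\C(A)$ are the elementary symmetric functions of the $g_j$. Replacing $g$ by $g^{m!}$ makes $P$ a linear system on $A$, and (3) holds since $\eta$ is small.
\end{proof}

\subsection{A Schwarz lemma}
Call an effective divisor $R$ on $Y$ \emph{negligible} if its strict transform $\widetilde R$ satisfies $\widetilde R\cdot w^{n-1}=o(N^n)$ for every bounded nef $w$. For pseudo-effective divisors on $Y$, write $D\lhd D'$ if for every constant $\epsilon>0$ there are a constant $C$ and a negligible $R$ with
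\[
D\preceq CD'+\epsilon M+R .
\]
This relation is transitive, additive in $D$, and compatible with the action of $G$.

\begin{Lem}\label{cross}
Let $1\in I$ with $|I|\ge2$, and suppose that $R_I\lhd K_0$ fails. Let $R^I$ be the sum of the prime divisors of $Y$ whose inertia group does not preserve $I$. Then $R^I\lhd K_1$.
\end{Lem}

\begin{proof}
We may assume that $e=|I|<m$ and $2\in I$.

\emph{Step 1: a nef b-divisor that detects $R^I$.} By Proposition~\ref{pol}(3), there are $c,c_0\in\C(Y)$ with poles bounded by $H$ such that $c$ has the same stabilizer as $I$ and $c_0$ generates $\C(Y)$ over $\C(W)$. We measure them against $H$. For a constant integer $\kappa\ge1$, let $p_\kappa$ be given by Lemma~\ref{jets}(3) for the nonzero coefficients of their minimal polynomials over $\C(W)$. Put
\[
T=2p_1+2z(\operatorname{disc}c_0),\qquad w_\kappa=\bigl(z(c)+n_\kappa(c)\bigr)/\kappa .
\]
These lie in $\mathcal B$. Moreover $w_\kappa$ is nef, and $w_\kappa\preceq C_0M$ with $C_0$ independent of $\kappa$.

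We have $\deg p_\kappa\to0$ as $\kappa\to\infty$. Indeed, $p_\kappa$ is at most a nef b-divisor $\preceq CK_1+CM/\kappa$. If its degree did not tend to zero, then by letting $\kappa$ grow slowly with the index we would get a controlled b-divisor of positive degree.

Let $D$ be a component of $R^I$ not contained in $E$ or $R_1$, and let $\sigma$ generate its inertia group. Then $\sigma\in G_A$ and $\sigma c\ne c$. Expand $\vartheta c$ as a Puiseux series along the flow of an invariant vector field transverse to the image of $D$ in $A$. The first term with nonintegral exponent has order $\ord_Dz(c-\sigma c)$, and differentiation does not kill it. Hence $\ord_Dn_\kappa(c)\ge\kappa-\ord_Dz(c-\sigma c)$. This gives
\[
R^I\preceq(\text{trace of }w_\kappa)+CH/\kappa+E+R_1 .
\]
By Lemma~\ref{hodge}(1) and \eqref{basic}, it is now enough to show that $\deg w_\kappa\to0$. We shall prove that
\begin{equation}\label{goal}
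\deg w_\kappa\le\kappa^{-1}\deg H+2\deg p_\kappa .
\end{equation}

\emph{Step 2: the region where $I$ is separated from the other sheets.} Since $R_I\lhd K_0$ fails, there is a constant $a\ge1$ such that no inequality $R_I\preceq CK_0+M/a+R$ holds with $R$ negligible. Fix a constant $\lambda\ge m$, and take $\theta$ and $g$ from Lemma~\ref{aux}. Let $R'$ be the sum of the components in Lemma~\ref{aux}(3). Then
\[
R_I-R'\le\Wr/\theta+R_A/a\preceq K_0/\theta+M/a,
\]
so $R'$ is not negligible.

Let $\Psi_i$ range over the nonzero elementary symmetric functions of the $g_j$, with $\Psi_i$ of degree $i$. Let $p$ be given by Lemma~\ref{jets}(3) for these functions and the integer $k$. Define
\begin{gather*}
\tau=2p+2(a+1)u_2,\qquad
\gamma_i=\max\Bigl(-u_2,\ \max_{0\le j\le k}\frac{n_j(\Psi_i)-j\tau}{k}\Bigr),\\
\varphi_+=-\max_{i>m-e}\gamma_i,\qquad
\varphi_-=\max\Bigl(0,\ \max_i\gamma_i,\ \max_{j\notin I}u_j\Bigr),\qquad
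b=\max(0,\varphi_+-\lambda\varphi_-).
\end{gather*}
For $j>k$ we have $n_j(\Psi_i)-j\tau\le2jp-j\tau\le-ku_2$. Therefore
\begin{equation}\label{psi}
\log\|\widetilde\Psi_i\|_\tau\le k\gamma_i .
\end{equation}

All these b-divisors lie in $\mathcal U$. For $u_j$ ($j\neq1$), $p$ and $\tau$ this follows from Lemmas~\ref{jets} and~\ref{aux}(2). For $\gamma_i$, write $\tau=\tau_1-\tau_2$ with $\tau_1,\tau_2$ effective and controlled. Adding $z(\Psi_i)+k\tau_1$ to $\max_j(n_j(\Psi_i)-j\tau)$ gives a maximum of effective nef b-divisors, which is at most $z(\Psi_i)+n_k(\Psi_i)+k\tau_1+k\tau_2$.

Along a component of $R'$ we have $\tau\ge a+1$, so $n_j(\Psi_i)-j\tau\le n_0(\Psi_i)$ there. For $i>m-e$, each monomial of $\Psi_i$ involves a sheet of $I$. Hence $\varphi_+\ge\frac12$ and $\varphi_-\le\frac1{4\lambda}$ along that component, and $b\ge\frac14\widetilde R'$. Thus $\langle b\,w^{n-1}\rangle>0$ for some bounded nef $w$.

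\emph{Step 3: the estimate where $b>0$.} Fix a valuation with $b>0$, so that all b-divisors become real numbers. Then $u_2\ge\varphi_+>0$. Put $\tau'=\tau+p_\kappa>0$ and $T'=T+\tau'$.

Let $\rho\ge T'$. In $\mathcal T_\rho$, the coefficients of the minimal polynomial of $\tilde c_0$ differ from their constant terms by at most $e^{2p_1-\rho}$. This is less than the square of the absolute value of the discriminant at $\zeta=0$. By Hensel's lemma $\tilde c_0\in\mathcal T_\rho$. The series $\tilde g_j$, and the series $\tilde c_{I'}$ of the conjugates of $c$, indexed by $I'\in G\cdot I$, then lie in the fraction field of $\mathcal T_\rho$. They are integral over $\mathcal T_\rho$, so they lie in it.

Let $G_j$ be $\tilde g_j$ divided by a scalar of absolute value $e^{k\varphi_-}$. By \eqref{psi}, it is integral over the unit ball of $\mathcal T_{\tau'}$. We claim that, for $\rho\ge T'$,
\begin{equation}\label{gap}
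\log\|G_j\|_\rho\ge-2k\varphi_+/\lambda\quad(j\notin I),\qquad
\log\|G_j\|_\rho\le-k\varphi_+/m\quad(j\in I).
\end{equation}
The first inequality comes from the constant term. For the second, let $j\in I\setminus\{1\}$ and put $y=\min(\log\|\tilde g_j\|_\rho,-k\varphi_-)$. The number $i$ of series $\tilde g_l$ of norm at least $e^y$ exceeds $m-e$, and their product is the dominant term of $\widetilde\Psi_i$. So $my\le-k\varphi_+$ by \eqref{psi}. Since $\varphi_+>m\varphi_-$, this proves \eqref{gap}.

We now prove by induction on $j\le\kappa$ that every coefficient of $\tilde c$ of degree $j$ has absolute value at most
\begin{equation}\label{coef}
\exp(\kappa p_\kappa+j\tau'+2j\epsilon'),\qquad\text{where }\epsilon'=6m^2|G|\,\kappa T'/\lambda .
\end{equation}
This is clear for $j=0$. For $j\ge1$, let $Q$ be the part of $\tilde c$ of degree less than $j$. Let $h_{I'}$ be $\tilde c_{I'}-Q$ divided by a scalar of absolute value $\exp(\kappa p_\kappa+2(j-1)\epsilon')$. By induction and Lemma~\ref{jets}(3), every $h_{I'}$ is integral over the unit ball of $\mathcal T_{\tau'}$. The series $h_I$ vanishes to order $j$. Let $e^\beta$ be the largest absolute value of its coefficients of degree $j$. We must show that $\beta\le j\tau'+2\epsilon'$, and may assume that $\beta\ge0$.

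Choose positive integers $r,s$ with
\[
2\kappa T'<\frac sr\cdot\frac{k\varphi_+}m<3\kappa T' .
\]
Adjoin to the scalars a variable $t$ with the Gauss norm, and put
\[
F=\prod_{I'\in G\cdot I}\Bigl(h_{I'}^{\,r}-1+\prod_{i\in I'}(1+tG_i^{\,s})\Bigr).
\]
This product is symmetric under $G_A$. It is therefore a polynomial in $Q$ and in Taylor series of functions on $A$, and lies in the fraction field of $\mathcal T_{\tau'}$. It is also integral over the unit ball, so $\|F\|_{\tau'}\le1$. Thus $\psi(\rho)=\frac1r\log\|F\|_\rho$ is convex on $[\tau',\infty)$, with $\psi(\tau')\le0$.

For $T'\le\rho\le2T'$ we have $\log\|h_I\|_\rho\ge\beta-j\rho\ge-2\kappa T'$. By \eqref{gap}, the factor indexed by $I$ has norm $\|h_I\|_\rho^r$. Each other factor has norm between $\max_{i\in I'}\|G_i\|_\rho^{sm}$ and $1$, and $I'$ contains a sheet outside $I$. Hence
\[
-\epsilon'\le\psi(\rho)-\log\|h_I\|_\rho\le0 .
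\]
So $\psi(T')\ge\beta-jT'-\epsilon'$ and $\psi(T')-\psi(2T')\ge jT'-\epsilon'$. Convexity gives
\[
0\ge\psi(\tau')\ge\psi(T')+\frac{T'-\tau'}{T'}\bigl(\psi(T')-\psi(2T')\bigr)\ge\beta-j\tau'-2\epsilon',
\]
which proves \eqref{coef}.

\emph{Step 4: conclusion.} By \eqref{coef}, at every valuation with $b>0$ we have $w_\kappa\le\Xi$, where
\[
\Xi=\frac{z(c)}\kappa+\tau+2p_\kappa+\frac{12m^2|G|\,\kappa}{\lambda}\,(T+\tau+p_\kappa)\in\mathcal B .
\]
Apply Lemma~\ref{hodge}(2) to $b$ and $\max(0,w_\kappa-\Xi)$. It gives $\deg w_\kappa\le\deg\Xi$. Now $\deg\tau=0$, and $w_\kappa$, $T$ and $p_\kappa$ do not depend on $\lambda$. Letting $\lambda\to\infty$ proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{core}]
We first find a sheet $j\ne1$ with $K_j\lhd K_1$. If $R_I\lhd K_0$ for every $I$, any sheet will do. Otherwise, choose $I$ of least cardinality for which this fails. After translating by $G$ and renumbering, we may assume that $1,2\in I$.

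Let $D$ be a component of $R_2$, and let $I'$ be the orbit of the sheet $2$ under its inertia group. If $|I'|<|I|$, then $D\le R_{I'}\lhd K_0$. If $I'=I$, then $D\le R_1$. In the remaining case the inertia group does not preserve $I$, so $D\le R^I$. By Lemma~\ref{cross}, $R_2\lhd K_1$, and hence $K_2\lhd K_1$.

The set $\{\sigma\in G\mid\sigma K_1\lhd K_1\}$ is a subgroup that strictly contains the stabilizer of the sheet $1$. By primitivity it is $G$. So $M\lhd K_1$ by \eqref{basic}. Thus $N\preceq L+R$, with $L=CK_1+\frac1{8n}M$ and $R$ negligible.

Let $w$ be $\frac1l$ times the mobile part of $|lL|$. As $l$ becomes large and divisible, $w^n$ and $L\cdot w^{n-1}$ both tend to $\operatorname{vol}(L)\ge(8n)^{-n}N^n$. Likewise $R\cdot w^{n-1}$ and $\widetilde R\cdot w^{n-1}$ have the same limit, because positive intersection products compute restricted volumes \cite{BFJ,ELMNP}. For suitable $l$ we therefore have $N\cdot w^{n-1}\le4w^n$. Siu's inequality gives
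\[
N\preceq4nw\preceq4nCK_1+\tfrac12M,
\]
which contradicts \eqref{test}.
\end{proof}

\section{Proof of the theorem}

Let $\gamma$ be an automorphism of finite order with a fixed point. If its eigenvalues on the tangent space are $e^{2\pi ia_j}$ with $0\le a_j<1$, its \emph{age} is $\sum a_j$. Surface factors enter the theorem only through the next statement.

\begin{Prop}\label{age}
Suppose that an abelian $n$-fold $A$ has an automorphism $\gamma\neq1$ of order at most $d$, with a fixed point and of age at most $1$. Then $A$ has a $C$-small factor, with $C=C(n,d)$.
\end{Prop}

\begin{proof}
Take the fixed point as origin. The cyclotomic factors of $\gamma$ give an isogeny $A\to\prod_rA_r$ of bounded degree, where the eigenvalues on $A_r$ are primitive $r$-th roots of unity. Choose $r>1$ with $A_r\ne0$.

If two of the eigenvalues on $\operatorname{Lie}A_r$ are inverse to each other, they contribute $1$ to the age, so $A_r$ is a surface. Otherwise either $r=2$ and $A_r$ is an elliptic curve, or $r\ge3$ and the eigenvalues form a CM type. In the last case $A_r$ is determined by this type and by the $\mathbb Z[e^{2\pi i/r}]$-module $H_1(A_r,\mathbb Z)$. There are finitely many possibilities, so $A_r$ has a polarization of bounded degree.
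\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $A\dashrightarrow U$ have degree at most $d$, with $U$ uniruled. We may assume that $n\ge3$. The conclusion is unaffected by isogenies of bounded degree.

Consider the fields $\C(U)\subset K\subset\C(A)$ such that the Galois closure of $\C(A)/K$ is the function field of an abelian variety. One of them is $\C(A)$. Choose a minimal one, and replace $A$ by the corresponding abelian variety, which covers it by an isogeny of degree at most $d!$. Then $K=\C(X)$ with $X=A/\Gamma$ and $|\Gamma|\le d!$.

By Proposition~\ref{age}, we may assume that every nontrivial element of $\Gamma$ with a fixed point has age greater than $1$. Then $\Gamma$ acts freely in codimension one, and $X$ is terminal by the Reid--Tai criterion. As $K_X$ is torsion, $X$ is not uniruled, so $K\ne\C(U)$.

Let $\C(W)$ be a maximal proper subfield of $K$ containing $\C(U)$. The Galois closure of $A$ over $W$ has degree at most $d!$. By the minimality of $K$, it is not birational to an abelian variety. So we are in the situation of Section~4.

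By Propositions~\ref{core} and~\ref{sesh}, $W$ has a fibration whose fibers have bounded $H$-degree. The components of their preimages in $A$ are the fibers of a fibration of $A$, and have bounded $H$-degree. By Proposition~\ref{pol}(3), the hypothesis of Proposition~\ref{fib} holds. Hence $A$ has a small factor.

Conversely, let $A\to A_1\times A_2$ exhibit a $C$-small factor. Then $\irr(A_1)$ is bounded. For a surface this is \cite[Corollary D]{CS}, and otherwise we embed $A_1$ by three times the polarization and project. This gives a map of bounded degree from $A$ onto $\mathbb P^{\dim A_1}\times A_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A polarization of bounded degree bounds $\irr(A)$, and $\irr(E\times S)\le8$ for an elliptic curve $E$ and an abelian surface $S$. For the other implications, apply Theorem~\ref{main}. If $A_2=0$ and $n\geq3$, then $A_1$, and hence $A$, has a polarization of bounded degree. If $A_2\ne0$, then $A$ is not simple, and for $n=3$ the two factors have dimensions one and two.
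\end{proof}

\begin{thebibliography}{ELMNP}

\bibitem[AP]{AP} A.~Alzati and G.~P.~Pirola, \emph{On the holomorphic length of a complex projective variety}, Arch. Math. \textbf{59} (1992).

\bibitem[Bir]{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[Ch]{Chen} N.~Chen, \emph{Degree of irrationality of very general abelian surfaces}, Algebra Number Theory \textbf{13} (2019).

\bibitem[CM]{CM} N.~Chen and O.~Martin, \emph{A primer on measures of irrationality}, arXiv:2509.03783.

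\bibitem[CS]{CS} N.~Chen and D.~Stapleton, \emph{Fano hypersurfaces with arbitrarily large degrees of irrationality}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[CMNP]{CMNP} E.~Colombo, O.~Martin, J.~C.~Naranjo and G.~P.~Pirola, \emph{Degree of irrationality of a very general abelian variety}, arXiv:1906.11309.

\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[ELMNP]{ELMNP} L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, M.~Nakamaye and M.~Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J. Math. \textbf{131} (2009).

\bibitem[HM]{HM} C.~Hacon and J.~McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006).

\bibitem[HJY]{HJY} S.~Huang, Z.~Jiang and X.~Yang, \emph{Degree of irrationality of abelian surfaces}, arXiv:2609.02169.

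\bibitem[HK]{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[Ka]{Kaw} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981).

\bibitem[KL]{KL} J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, in Algebra, Arithmetic, and Geometry, Vol.~II, Birkh\"auser, 2009.

\bibitem[Ku]{Kul} Vik.~S.~Kulikov, \emph{On Chisini's conjecture}, Izv. Math. \textbf{63} (1999).

\bibitem[La]{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[Lee]{Lee} Y.~Lee, \emph{Degree of irrationality of a product of two elliptic curves}, arXiv:2608.22178.

\bibitem[Ma]{Mar} O.~Martin, \emph{The degree of irrationality of most abelian surfaces is 4}, arXiv:1911.00296.

\end{thebibliography}

\end{document}
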